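# Approximate optimality with constant ratio in metric matching models

Claude

*Autonomous unpublished manuscript*

**Abstract.** A set of $n$ servers is placed in a metric space, and $n$ requests arrive one at a time, independently and with a common distribution. Each must be matched on arrival to a free server, at a cost equal to the distance. Gupta, Guruganesh, Peng and Wajc asked whether some policy comes within a constant factor of the clairvoyant optimum on every metric space. We show that the answer is yes, even when nothing is known about the distribution: a randomized policy based on network flows has ratio at most 25, and a deterministic threshold policy has ratio at most 83. The proof uses a family of workload relaxations to obtain a square-root law for empirical transport costs. The same law gives the optimal order of the ratio when the cost is any power $p\ge1$ of the distance.

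## 1 Introduction

This paper concerns a matching model in which supply is fixed in advance and demand is random. There are $n$ servers at arbitrary locations in a metric space. Requests arrive in sequence, each is assigned immediately and permanently to an unused server, and the distance between the two is paid. The expected total cost $\eta$ is compared with the expected cost $\eta^*$ of the best matching in hindsight. Dispatch in a ride-hailing system is the standard application.

The problem was introduced, for adversarial requests, in [9, 13]. Some statistical assumption is needed for a constant ratio: even when an arbitrary list of requests is presented in random order, the optimal ratio is $\Theta(\log n)$ [16].

For i.i.d. requests with a *known* distribution, Gupta, Guruganesh, Peng and Wajc [7] obtained the ratio $O((\log\log\log n)^2)$ on general metrics, and 9 on trees. They asked whether a constant is possible in general, and whether the bound $O(\log n)$ inherited from [16] can be improved when the distribution is *unknown*. To our knowledge, these have remained the best bounds for general metrics.

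Theorem 2.4 answers both questions. A single policy, which uses no information about the distribution, satisfies
$$
\eta^*\le \eta\le 25\,\eta^* \tag{1}
$$
for every metric space, every placement of the servers and every distribution. For costs equal to the $p$th power of the distance, the same policy attains the optimal order of the ratio. This is constant for $p<2$, logarithmic for $p=2$, and $n^{p/2-1}$ for $p>2$.

The approach resembles that of Bušić and Meyn [3], who treat an infinite-horizon matching model with holding costs. They retain only an aggregate imbalance, the *workload*. The resulting relaxation bounds the optimal cost from below, and is simple enough to evaluate. The gap between the true cost and the *effective cost* of the relaxation is then controlled separately, using randomized policies built from network flows.

A general metric space offers no obvious workload. We let the sample define one: an optimal transport plan for $2k$ sample points divides the distribution into $2k$ classes, and the workload records the demand in each class. The effective cost obeys diffusion scaling, and the gap is the cost of the same problem with twice as many points. Iteration gives the square-root law
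$$
\sqrt k\;\mathsf E\,D(\mu_k,\mu)\le 7\sqrt n\;\mathsf E\,D(\mu_n,\mu),\qquad 1\le k\le n, \tag{2}
$$
where $\mu_k$ is the empirical distribution of $k$ samples from $\mu$, and $D$ is the transport distance. This inequality is the main new ingredient. No theorem from [3] is required.

The prior work [7] is the closest to ours. Its policy keeps the free servers uniformly distributed, and its analysis bounds the resulting transport costs through tree embeddings, which are replaced here by (2). A related simulation-based policy is studied in [4]. We remove the need to know $\mu$ by treating the current request as exchangeable with its predecessors, a device familiar from secretary problems [12]. The working paper [5], which we know only by its title, appears to treat unknown distributions in the model of [4], and may overlap with this step.

Constant ratios were previously obtained in Euclidean spaces under uniformity or smoothness assumptions [2, 10, 15, 18]. Near-clairvoyant performance for a two-sided model on the line is the subject of [11].

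Section 2 introduces the model, the relaxation and the flow policy, and ends with the main results. Section 3 proves (1) and (2). A deterministic threshold policy is constructed in Section 4, and Section 5 lists open problems. Supporting proofs are collected in the Appendix.

## 2 Metric matching model

### 2.1 Model

Let $(\mathsf X,d)$ be a complete separable metric space, and fix $p\ge1$. Probability measures on $\mathsf X$ are assumed to have a finite $p$th moment.

The servers are located at $s_1,\dots,s_n$, with repetitions allowed, and $\nu$ denotes their empirical distribution. The requests $R_1,\dots,R_n$ are i.i.d. with law $\mu$, and $\mu_t$ denotes the empirical distribution of the first $t$ of them.

Let $\mathcal S_t\subset\{1,\dots,n\}$ index the servers that are free when $R_t$ arrives. A policy selects $U_t\in\mathcal S_t$ using $R_1,\dots,R_t$ and independent randomization, and then $\mathcal S_{t+1}=\mathcal S_t\setminus\{U_t\}$. The policy is *distribution-free* if it does not depend on $\mu$. Its cost is
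$$
\eta=\mathsf E\sum_{t=1}^n d(R_t,s_{U_t})^p .
$$
For $m\le n$, let $\eta^*_m$ be the expected minimum cost of assigning $R_1,\dots,R_m$ to distinct servers in hindsight. We write $\eta^*=\eta^*_n$, and set $\omega=(\eta^*/n)^{1/p}$.

### 2.2 Transport costs

Let $D(\alpha,\beta)^p$ be the minimum of $\mathsf E\,d(X,Y)^p$ over couplings $(X,Y)$ of $\alpha$ and $\beta$. The following facts are standard [17, Chapters 4–6].

* The minimum is attained, and $D$ is a metric.
* $D^p$ is jointly convex: $D(\mathsf E\alpha,\mathsf E\beta)^p\le\mathsf E\,D(\alpha,\beta)^p$ for random measures $\alpha,\beta$.
* If $p=1$, then $D(\alpha,\beta)=\|\alpha-\beta\|_{\rm KR}$, where $\|\sigma\|_{\rm KR}=\sup\{\int f\,d\sigma: f\text{ is 1-Lipschitz}\}$ for a signed measure $\sigma$ of total mass zero.

Write $\|Z\|_p=(\mathsf E|Z|^p)^{1/p}$. By Birkhoff's theorem, transport between two lists of equal length is a matching problem, so that $\omega=\|D(\mu_n,\nu)\|_p$.

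For any distribution $\alpha$ and any $k\ge1$, the *sampling cost* is
$$
e_\alpha(k)=\|D(\alpha_k,\alpha)\|_p ,
$$
where $\alpha_k$ is the empirical distribution of $k$ independent samples from $\alpha$. The next lemma is proved in Appendix A.

**Lemma 2.1.**

(i) $e_\alpha(k)$ is non-increasing in $k$. If $p=1$, then $k\,e_\alpha(k)$ is non-decreasing.

(ii) Let $\alpha$ be the empirical distribution of a finite list, and $\beta$ that of $k$ entries drawn without replacement. Then $\|D(\beta,\alpha)\|_p\le e_\alpha(k)$.

(iii) $D(\mu,\nu)\le\omega$, $\ e_\mu(n)\le2\omega$, and $e_\nu(n)\le2\omega$.

### 2.3 Workload

A *class structure* of size $K$ is a list of distributions $\pi_1,\dots,\pi_K$ whose average is $\mu$. The classes may overlap. A request can then be generated by drawing a class $i$ uniformly, followed by a location from $\pi_i$.

The relaxation discards the locations and keeps only the vector $N(t)$ of class counts. The *workload* $N(t)-(t/K)\mathbf 1$ is a zero-mean random walk in $\mathbb R^K$. The *effective cost* of a probability vector $x\in\mathbb R^K$ is
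$$
\bar c(x)=D\Bigl(\sum_i x_i\pi_i,\ \mu\Bigr).
$$

Part (i) below, with Lemma 2.1(iii), shows that the relaxation gives a lower bound on the clairvoyant cost, to within a factor of two in $\omega$. Part (ii) transfers this bound to a state in which half of the classes are empty. Both hold for every class structure.

**Proposition 2.2.**

(i) $\|\bar c(N(n)/n)\|_p\le e_\mu(n)$.

(ii) Suppose $K=2k$ with $k\le n$, and let $I$ be a uniformly random $k$-subset of the classes. Then
$$
\|\bar c(\mathbf 1_I/k)\|_p\le 2p\sqrt{n/k}\;e_\mu(n).
$$

*Proof.* Write $N=N(n)$. The conditional mean of $\mu_n$ given $N$ is $\sum_i (N_i/n)\pi_i$, so (i) follows from convexity.

The argument for (ii) is a version of the contraction principle [14, Chapter 4]. Realize $I$ as the set of indices of the $k$ largest counts, with ties broken uniformly at random. The counts are exchangeable, so $I$ is uniform. By the same symmetry, $\mathsf E[N_i\mid I]$ equals $(1+\theta)n/(2k)$ for $i\in I$, and $(1-\theta)n/(2k)$ for $i\notin I$, where
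$$
\theta=\frac1n\,\mathsf E\Bigl[\sum_{i\in I}N_i-\sum_{i\notin I}N_i\Bigr]\in[0,1].
$$
Put $\pi_I=k^{-1}\sum_{i\in I}\pi_i$ and $\pi_I^\theta=(1-\theta)\mu+\theta\pi_I$. Then $\mathsf E[\sum_i(N_i/n)\pi_i\mid I]=\pi_I^\theta$, and (i) together with convexity gives
$$
\|D(\pi_I^\theta,\mu)\|_p\le e_\mu(n). \tag{3}
$$

We next bound $\theta$ from below. The set $I$ does at least as well as the set that takes the larger count from each pair $(N_{2l-1},N_{2l})$. Hence $\theta\ge (k/n)\,\mathsf E|\Delta|$, where $\Delta=N_1-N_2$. This is a sum of $n$ independent symmetric variables with values in $\{0,\pm1\}$, each non-zero with probability $1/k$. With $\lambda=n/k\ge1$,
$$
\mathsf E\Delta^2=\lambda,\qquad \mathsf E\Delta^4\le\lambda+3\lambda^2\le4\lambda^2 .
$$
Hölder's inequality gives $\mathsf E|\Delta|\ge(\mathsf E\Delta^2)^{3/2}(\mathsf E\Delta^4)^{-1/2}\ge\frac12\sqrt\lambda$. Therefore
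$$
\theta\ge\tfrac12\sqrt{k/n}. \tag{4}
$$

Finally, convexity gives $D(\pi_I,\pi_I^\theta)^p\le(1-\theta)D(\pi_I,\mu)^p$. By the triangle inequality and the bound $(1-\theta)^{1/p}\le1-\theta/p$,
$$
D(\pi_I,\mu)\le(1-\theta/p)\,D(\pi_I,\mu)+D(\pi_I^\theta,\mu).
$$
Thus $\bar c(\mathbf 1_I/k)=D(\pi_I,\mu)\le(p/\theta)D(\pi_I^\theta,\mu)$, and (ii) follows from (3) and (4). ∎

### 2.4 Randomized policies and network flows

At time $t$ there are $k=n-t+1$ free servers. Let $\nu^t$ be their empirical distribution. Consider the transportation problem from *all requests seen so far* to the free servers:
$$
\min_{F\ge0}\ \sum_{i\le t}\sum_{j\in\mathcal S_t}F(i,j)\,d(R_i,s_j)^p
\quad\text{subject to}\quad \sum_jF(i,j)=\frac1t,\quad \sum_iF(i,j)=\frac1k .
$$
Its value is $D(\mu_t,\nu^t)^p$. Let $F$ be the minimizer of least Euclidean norm. This is unique, so permuting the requests merely permutes the rows of $F$.

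The **flow policy** chooses $U_t=j$ with probability $tF(t,j)$. It is distribution-free and runs in polynomial time.

If $\mu$ is known, one may instead draw $U_t$ given $R_t$ from an optimal coupling of $\mu$ with a uniformly chosen free server. We call this the *informed flow policy*. When $\mu=\nu$ it is the policy of [7].

**Lemma 2.3.** Under either policy, $\mathcal S_t$ is a uniformly random subset of size $n-t+1$. The expected cost of step $t$ is $\mathsf E\,D(\mu_t,\nu^t)^p$ for the flow policy, and $\mathsf E\,D(\mu,\nu^t)^p$ for the informed policy.

*Proof.* For the flow policy we show by induction that $\mathcal S_t$ is uniform and independent of $(\mu_{t-1},R_t,\dots,R_n)$. This is trivial for $t=1$, where $\mu_0$ is omitted.

Suppose it holds at time $t$. Then $\mathcal S_t$ is independent of $(\mu_t,R_t,\dots,R_n)$. Condition on $\mathcal H=(\mathcal S_t,\mu_t,R_{t+1},\dots,R_n)$. By this independence and the exchangeability of the requests, $R_t$ has conditional law $\mu_t$. The conditional law of $(R_t,U_t)$ is therefore
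$$
\sum_{i,j}F(i,j)\,\delta_{(R_i,j)},
$$
which depends only on $\mu_t$ and $\mathcal S_t$. So the conditional expected cost is $D(\mu_t,\nu^t)^p$, and $U_t$ is conditionally uniform on $\mathcal S_t$. It follows that $\mathcal S_{t+1}$ is uniform and independent of $(\mu_t,R_{t+1},\dots,R_n)$.

For the informed policy, $R_t$ has law $\mu$ given $\mathcal S_t$, and both claims follow directly from the definition. ∎

### 2.5 Approximate optimality

The dependence on $p$ is expressed through
$$
\kappa_p(n)=\frac1n\sum_{k=1}^n\Bigl(\frac nk\Bigr)^{p/2}.
$$
This is at most $2/(2-p)$ for $p<2$. It is the harmonic number for $p=2$, and is of order $n^{p/2-1}$ for $p>2$.

**Theorem 2.4 (Approximate Optimality With Constant Ratio).** Statements (i) and (ii) hold for every metric space, every list of servers and every $\mu$.

(i) If $p=1$, the flow policy satisfies $\eta\le25\,\eta^*$, and the informed flow policy satisfies $\eta\le13\,\eta^*$.

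(ii) For every $p\ge1$, the flow policy satisfies $\eta\le2(29p)^p\kappa_p(n)\,\eta^*$.

(iii) The order in (ii) is optimal. For each $p$ there is $c_p>0$ such that, for every $n$, some instance on $[0,1]$ has $\eta\ge c_p\kappa_p(n)\,\eta^*>0$ under every policy, even if $\mu$ is known.

Randomization is not essential when $p=1$.

**Theorem 2.5.** Let $p=1$. For each integer threshold $1\le\tau\le n/2$ there is a deterministic, distribution-free policy with
$$
\eta\le\Bigl(1+400\sqrt{\tau/n}\Bigr)\eta^*+\frac{4n}{\tau}\,\eta^*_{\,n-\lfloor\tau/2\rfloor}. \tag{5}
$$
For $\tau=\lfloor n/2\rfloor$, the policy also satisfies $\eta\le83\,\eta^*$.

The last term in (5) is a cost with spare servers. In low dimension it is negligible, and the policy is asymptotically optimal.

**Corollary 2.6.** Let $p=1$, and let the servers and requests be independent and uniform on $[0,1]$ or on $[0,1]^2$. Average $\eta$ and $\eta^*$ over the servers. With $\tau=\lfloor n(\log n)^{-1/5}\rfloor$, the policy of Theorem 2.5 satisfies $\eta/\eta^*\to1$ as $n\to\infty$.

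## 3 Performance of the flow policy

*Proof of Theorem 2.4.* The first step proves the square-root law, the second applies it to the policy, and the third gives the lower bounds.

**Step 1.** The following result contains (2).

**Proposition 3.1.** For every distribution $\mu$, every $p\ge1$ and all $1\le k\le n$,
$$
\sqrt k\;e_\mu(k)\le7p\,\sqrt n\;e_\mu(n).
$$

*Proof.* Fix $k\le n$ and points $x_1,\dots,x_{2k}$, with empirical distribution $\beta$. An optimal coupling of $\beta$ and $\mu$ spreads each $x_i$ according to a distribution $\pi_i$, with
$$
\frac1{2k}\sum_i\pi_i=\mu,\qquad \frac1{2k}\sum_i\int d(x_i,y)^p\,\pi_i(dy)=D(\beta,\mu)^p .
$$
The $\pi_i$ form a class structure of size $2k$.

Let $I$ be a uniformly random $k$-subset of $\{1,\dots,2k\}$, and let $\beta_I$ be the empirical distribution of $(x_i:i\in I)$. As before, put $\pi_I=k^{-1}\sum_{i\in I}\pi_i$. The cost of $\beta_I$ is at most an effective cost plus a gap:
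$$
D(\beta_I,\mu)\le\bar c(\mathbf 1_I/k)+D(\beta_I,\pi_I).
$$
The first term is bounded by Proposition 2.2(ii). For the gap, send each $x_i$ to $\pi_i$. Every index belongs to $I$ with probability $\frac12$, so
$$
\mathsf E\,D(\beta_I,\pi_I)^p\le\mathsf E\,\frac1k\sum_{i\in I}\int d(x_i,y)^p\,\pi_i(dy)=D(\beta,\mu)^p .
$$
Minkowski's inequality now gives, for every choice of the points,
$$
\bigl(\mathsf E\,D(\beta_I,\mu)^p\bigr)^{1/p}\le 2p\sqrt{n/k}\;e_\mu(n)+D(\beta,\mu).
$$

Now let the points be i.i.d. with law $\mu$. Then $\beta_I$ is the empirical distribution of $k$ independent samples, and taking $L^p$ norms gives
$$
e_\mu(k)\le2p\sqrt{n/k}\;e_\mu(n)+e_\mu(2k).
$$
In terms of $g(k)=\sqrt k\,e_\mu(k)$, this reads
$$
g(k)\le2p\,g(n)+g(2k)/\sqrt2,\qquad k\le n.
$$
For $n\le k\le2n$, Lemma 2.1(i) gives $g(k)\le\sqrt2\,g(n)$. Since $2+7/\sqrt2<7$, downward induction on $k$ yields $g(k)\le7p\,g(n)$ for all $k\le 2n$. ∎

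**Step 2.** Let $c_t$ be the expected cost of step $t$ under the flow policy, and put $k=n-t+1$. Lemma 2.3, the triangle inequality and Lemma 2.1(ii) give
$$
c_t^{1/p}\le e_\mu(t)+D(\mu,\nu)+e_\nu(k). \tag{6}
$$
For the informed policy the first term is absent.

Apply Proposition 3.1 to both $\mu$ and $\nu$, and then Lemma 2.1(iii):
$$
c_t^{1/p}\le\omega\Bigl(14p\sqrt{n/t}+1+14p\sqrt{n/k}\Bigr)\le29p\,\omega\sqrt{n/\min(t,k)} .
$$
Raising to the power $p$ and summing over $t$ proves (ii), since $n\omega^p=\eta^*$.

When $p=1$, Lemma 2.1(i) also gives $e_\alpha(k)\le(n/k)\,e_\alpha(n)$. Hence, for any $\alpha$,
$$
\sum_{k=1}^ne_\alpha(k)\le n\,e_\alpha(n)\int_0^1\min\Bigl(\frac1s,\frac7{\sqrt s}\Bigr)ds=(2+\ln49)\,n\,e_\alpha(n)\le5.9\,n\,e_\alpha(n).
$$
Summing (6) and using Lemma 2.1(iii) gives $\eta\le(1+4\cdot5.9)\eta^*$ for the flow policy, and $\eta\le(1+2\cdot5.9)\eta^*$ for the informed policy. This proves (i).

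**Step 3.** For (iii), take $\mu$ uniform on $[0,1]$ and $s_i=i/(n+1)$. The next lemma is proved in Appendix B.

**Lemma 3.2.** In this instance $0<\eta^*\le C_pn^{1-p/2}$, where $C_p$ depends only on $p$. Every policy has $\eta\ge2^{-p}/(p+1)$. If $p=2$, every policy has $\eta\ge\kappa_2(n)/12$.

For $p>2$ the product $\kappa_p(n)\eta^*$ is bounded in $n$, and the first lower bound gives (iii). The second gives (iii) for $p=2$. For $p<2$ it is enough that $\eta\ge\eta^*$. The theorem is proved. ∎

## 4 Construction of the threshold policy

Throughout this section $p=1$. As in [3], the policy has the form of an inventory rule. It acts myopically until the stock of free servers falls to a threshold, and the stock is rebalanced at that point and at later reviews. Moving servers onto sample points is also used in [18].

Set $k_0=n$, $k_1=\tau$, and $k_{j+1}=\lfloor k_j/2\rfloor$ for $j\ge1$. Every server has a *nominal position*, which is initially its true location. The **threshold policy** has two rules, with ties resolved in any fixed way.

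* Each request receives the free server whose nominal position is nearest.
* When the number of free servers falls to $k_j\ge1$, with $j\ge1$, there is a *review*. The nominal positions of the free servers are matched at minimum cost to the $k_j$ most recent requests, whose locations become the new nominal positions.

There are enough past requests because $k_j\le n/2$. No server is physically moved.

The cost between reviews is bounded by the following lemma, which is a truncated form of the bound for the greedy rule in [6]. It is proved in Appendix C.

**Lemma 4.1.** Let $V$ be a list of at least $m$ points. Let $\Psi$ be the expected minimum cost of assigning $m$ i.i.d. requests to distinct entries of $V$. If each request is given the nearest unused entry, then the first $t\le m$ requests have expected total cost at most $t\Psi/(m-t+1)$.

*Proof of Theorem 2.5.* Identify a list of points with its counting measure. Phase $j$ begins when $k_j$ servers are free, and ends when $k_{j+1}$ are free. We use the following notation.

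* $V_j$ and $V_j'$ are the nominal positions of the free servers at the start and at the end of phase $j$.
* $Q_j$ is the list of the last $k_j$ requests of the whole sequence, and $\Psi_j=\mathsf E\|V_j-Q_j\|_{\rm KR}$.
* $A_j$ is the expected sum, over phase $j$, of the distances from the requests to the nominal positions of their servers.

Thus $\Psi_0=\eta^*$, and $\Psi_j=0$ once $k_j=0$.

By the triangle inequality, the true cost is at most the nominal cost plus the total displacement at the reviews:
$$
\eta\le\sum_{j\ge0}\bigl(A_j+\mathsf E\|V_j'-V_{j+1}\|_{\rm KR}\bigr).
$$
The measures $V_j'-Q_{j+1}$ and $V_j-Q_j$ differ by the pairs matched in phase $j$. Therefore $\mathsf E\|V'_j-Q_{j+1}\|_{\rm KR}\le\Psi_j+A_j$, and
$$
\mathsf E\|V_j'-V_{j+1}\|_{\rm KR}\le\Psi_j+A_j+\Psi_{j+1}.
$$
For $j\ge1$, apply Lemma 4.1 conditionally on the past, with $m=k_j$ and $t=\lceil k_j/2\rceil$. This gives $A_j\le\Psi_j$. Combining these bounds,
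$$
\eta\le\eta^*+2A_0+4\sum_{j\ge1}\Psi_j. \tag{7}
$$

For $j\ge1$, the lists $V_j$ and $Q_j$ are independent i.i.d. samples of size $k_j$. Proposition 3.1 and Lemma 2.1(iii) give
$$
\Psi_j\le2k_j\,e_\mu(k_j)\le28\sqrt{k_j/n}\;\eta^*. \tag{8}
$$
Since $k_j\le2^{1-j}\tau$, the last term of (7) is at most $400\sqrt{\tau/n}\,\eta^*$. Lemma 4.1, with $m=n-\lfloor\tau/2\rfloor$ and $t=n-\tau$, gives $A_0\le(2n/\tau)\eta^*_m$. This proves (5).

Now let $\tau=\lfloor n/2\rfloor$, so that $k_j\le2^{-j}n$. Lemma 4.1 with $m=n$ gives $A_0\le\eta^*$.

By Jensen's inequality, the expected matching cost between two independent samples is non-decreasing in their common size. At size $n$ it is at most $2\eta^*$, since both samples can be matched to the servers. Hence $\Psi_j\le2\eta^*$. Using this for $j\le7$, and (8) for $j\ge8$,
$$
\sum_{j\ge1}\Psi_j\le\Bigl(14+\frac{28\cdot2^{-4}}{1-2^{-1/2}}\Bigr)\eta^*\le20\,\eta^* .
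$$
Substitution in (7) gives $\eta\le83\,\eta^*$. ∎

## 5 Conclusions

With i.i.d. demand, the lack of foresight costs only a constant factor in any metric space, and knowledge of the distribution is worth no more than a constant factor. The reason is the square-root law: the last $k$ requests have total expected cost $O(\sqrt{k/n})\,\eta^*$, whatever the geometry.

The best constant is not known. Suppose all $n$ servers are at mutual distance one and $\mu=\nu$. A step with $k$ free servers then costs at least $1-k/n$ on average, while $\eta^*=n(1-1/n)^n$. So for $p=1$ the optimal worst-case ratio lies between $e/2$ and 25.

Two extensions are left open. With more servers than requests, the bound $e_\mu(n)\le2\omega$ can fail, and we do not know whether a constant ratio is possible on every metric space. The same question arises for infinite-horizon models in which supply also arrives over time.

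## References

[1] M. Ajtai, J. Komlós and G. Tusnády. On optimal matchings. *Combinatorica* 4, 1984.

[2] E. Balkanski, Y. Faenza and N. Périvier. The power of greedy for online minimum cost matching on the line. *ACM EC*, 2023.

[3] A. Bušić and S. Meyn. Approximate optimality with bounded regret in dynamic matching models. arXiv:1411.1044.

[4] Y. Chen, Y. Kanoria, A. Kumar and W. Zhang. Feature-based dynamic matching. *Operations Research* 74, 2026.

[5] Feature-based dynamic matching in the dark. Working paper, WINE 2026, doi:10.2139/ssrn.6839679.

[6] M. Gairing and M. Klimm. Greedy metric minimum online matchings with random arrivals. *Operations Research Letters* 47, 2019.

[7] A. Gupta, G. Guruganesh, B. Peng and D. Wajc. Stochastic online metric matching. *ICALP*, 2019.

[8] W. Hoeffding. Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* 58, 1963.

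[9] B. Kalyanasundaram and K. Pruhs. Online weighted matching. *J. Algorithms* 14, 1993.

[10] Y. Kanoria. Dynamic spatial matching. *Ann. Appl. Probab.* 35, 2025.

[11] Y. Kanoria. Near-clairvoyant dynamic two-sided matching on the line. arXiv:2611.39087.

[12] T. Kesselheim, K. Radke, A. Tönnis and B. Vöcking. An optimal online algorithm for weighted bipartite matching and extensions to combinatorial auctions. *ESA*, 2013.

[13] S. Khuller, S. Mitchell and V. Vazirani. On-line algorithms for weighted bipartite matching and stable marriages. *Theoret. Comput. Sci.* 127, 1994.

[14] M. Ledoux and M. Talagrand. *Probability in Banach Spaces*. Springer, 1991.

[15] Y. Li, E. Vitercik and M. Yang. Smoothed analysis of online metric matching with a single sample: beyond metric distortion. Preprint, 2025.

[16] S. Raghvendra. A robust and optimal online algorithm for minimum metric bipartite matching. *APPROX*, 2016.

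[17] C. Villani. *Optimal Transport: Old and New*. Springer, 2009.

[18] M. Yang and S. H. Yu. Online metric matching: beyond the worst case. arXiv:2407.14785.

# Appendix

## A Sampling costs

*Proof of Lemma 2.1.* (i) The measure $\alpha_{k+1}$ is the average of the $k+1$ empirical distributions obtained by omitting one sample. Convexity gives $e_\alpha(k+1)\le e_\alpha(k)$. For $p=1$, the process $k(\alpha_k-\alpha)$ is a martingale, and $\|\cdot\|_{\rm KR}$ is a supremum of linear functionals. The second claim follows from Jensen's inequality.

(ii) This is Hoeffding's comparison [8]. Draw $k$ indices with replacement to form $\alpha_k$, and let $T$ be a uniformly random $k$-set of indices that contains them all. By symmetry $T$ is uniform, and given $T$ each drawn index is uniform on $T$. So $\mathsf E[\alpha_k\mid T]$ has the law of $\beta$, and convexity gives the bound.

(iii) Since $\mathsf E\mu_n=\mu$, convexity gives $D(\mu,\nu)\le\omega$. Then
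$$
e_\mu(n)\le\|D(\mu_n,\nu)\|_p+D(\nu,\mu)\le2\omega .
$$
For the last bound, draw independent pairs $(R_t,R_t')$ from an optimal coupling of $\mu$ and $\nu$, and let $\nu_n$ be the empirical distribution of the $R'_t$. Then $\|D(\nu_n,\mu_n)\|_p\le D(\mu,\nu)\le\omega$, and so
$$
e_\nu(n)\le\|D(\nu_n,\mu_n)\|_p+\|D(\mu_n,\nu)\|_p\le2\omega. \qquad ∎
$$

## B Step 3: Lower bounds on the line

*Proof of Lemma 3.2.* Clearly $\eta^*>0$. Match the $i$th smallest request to $s_i$. Each distance is at most $\sup_x|\mu_n([0,x])-x|+1/n$. By the Dvoretzky–Kiefer–Wolfowitz inequality, the supremum exceeds $y$ with probability at most $2e^{-2ny^2}$. This gives $\eta^*\le C_pn^{1-p/2}$.

The last request is independent of the one remaining server, so its expected cost is at least $\min_s\int_0^1|x-s|^p\,dx=2^{-p}/(p+1)$.

For $p=2$ we use a one-dimensional workload with a quadratic value function. Let $Z_k$ be the sum of the locations of the free servers, less $k/2$, at the time when $k$ of them remain. Then $Z_n=Z_0=0$. At the step $t=n-k+1$, put $\xi=R_t-\frac12$ and $u=s_{U_t}-R_t$, so that
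$$
Z_k-\xi=u+Z_{k-1}.
$$
Define $h_k(z)=z^2/k$ for $k\ge1$, and $h_0(0)=0$. The Cauchy–Schwarz inequality gives
$$
h_k(Z_k-\xi)\le u^2+h_{k-1}(Z_{k-1}).
$$
The variable $\xi$ is independent of $Z_k$, with mean zero and variance $1/12$. Hence
$$
\mathsf E u^2\ge\mathsf E\,h_k(Z_k)-\mathsf E\,h_{k-1}(Z_{k-1})+\frac1{12k}.
$$
Summing over $k$ gives $\eta\ge\kappa_2(n)/12$. ∎

## C The threshold policy

*Proof of Lemma 4.1.* Let $V^t$ be the list of unused entries after $t$ steps, and let $C_t$ be the cost so far. Let $M_t$ be the minimum cost of assigning $R_{t+1},\dots,R_m$ to distinct entries of $V^t$.

Suppose that an assignment attaining $M_t$ sends $R_{t+1}$ to $v'$, while the nearest-entry rule takes $v$. If a later request $R_i$ was assigned to $v$, reassign it to $v'$. Since
$$
d(R_i,v')\le d(R_i,v)+d(v,R_{t+1})+d(R_{t+1},v'),
$$
we obtain $M_{t+1}\le M_t+C_{t+1}-C_t$. The same bound is immediate if no later request used $v$. Therefore $\mathsf EM_t\le\Psi+\mathsf EC_t$.

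The remaining requests are i.i.d. and independent of $V^t$, so
$$
(m-t)\,\mathsf E[C_{t+1}-C_t]=\mathsf E\sum_{i>t}d(R_i,V^t)\le\mathsf EM_t\le\Psi+\mathsf EC_t .
$$
Thus $\Psi+\mathsf EC_t$ grows by a factor of at most $(m-t+1)/(m-t)$ at step $t+1$. The product telescopes to $\Psi+\mathsf EC_t\le\Psi\,(m+1)/(m-t+1)$, which is the claim. ∎

*Proof of Corollary 2.6.* Let $q\in\{1,2\}$ be the dimension. Put $\varepsilon=(\log n)^{-1/5}$ and $m=n-\lfloor\tau/2\rfloor$. The bound (5) holds for each list of servers, and hence also after averaging.

We bound $\eta^*_m$ by hierarchical matching, as in [10]. Let $L=\lceil q^{-1}\log_2n\rceil$. Match as many pairs as possible within the dyadic cubes of side $2^{-L}$, then within those of side $2^{1-L}$, and so on.

After a cube of volume $v$ has been processed, it holds $Y^+$ unmatched requests, where $Y$ is its number of requests less its number of servers. The variable $Y$ has mean $-a=-(n-m)v$ and variance at most $2nv$. Since $y^+\le(y+a)^2/(4a)$ for all $y$, we have $\mathsf EY^+\le n/(2(n-m))=O(1/\varepsilon)$. Consequently
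$$
\eta^*_m=O\Bigl(n2^{-L}+\varepsilon^{-1}\sum_{l=1}^L2^{(q-1)l}\Bigr).
$$
This is $O(\varepsilon^{-1}\log n)$ for $q=1$, and $O(\varepsilon^{-1}\sqrt n)$ for $q=2$.

For a constant $c>0$, we have $\eta^*\ge c\sqrt n$ when $q=1$, by the test function $f(x)=x$. When $q=2$, the theorem of Ajtai, Komlós and Tusnády [1] gives $\eta^*\ge c\sqrt{n\log n}$. In both cases (5) yields
$$
\eta/\eta^*\le1+O\bigl(\sqrt\varepsilon+\varepsilon^{-2}(\log n)^{-1/2}\bigr)=1+O\bigl((\log n)^{-1/10}\bigr). \qquad ∎
$$
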